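\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conj}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
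\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Ktop}{\mathrm{K}^{\mathrm{top}}}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\Bcry}{B_{\mathrm{crys}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Locsm}{\mathrm{Loc}^{\mathrm{sm}}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}
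\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Comparison theorems for non-commutative surfaces]{The lattice conjecture and crystalline comparison for non-commutative projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two comparison conjectures for smooth proper categories without assuming a geometric realization. First, we prove Blanc's lattice conjecture for every smooth non-commutative projective surface. Next, for such a surface with good reduction over a $p$-adic field, we prove Matsumoto's crystalline comparison conjecture up to numerical equivalence: the $K(1)$-local $K$-theory of the generic fibre, divided by the radical of the Euler pairing, is the crystalline representation attached to the topological periodic homology of the special fibre. Finally, we show that the resulting Hodge structures and Galois representations occur in the cohomology of a smooth projective variety. The main step is a moving lemma, which computes $K$-theory from smooth parts of the moduli stacks of objects.
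\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the cohomology of non-commutative algebraic varieties which are not given inside a commutative one. For non-commutative projective surfaces we construct enough classes in $K$-theory to account for all of periodic cyclic homology, and we deduce comparison theorems over $\bC$ and over $p$-adic fields.

\begin{notation}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with ring of integers $\sO_K$ and perfect residue field $k$. Put $W=W(k)$, and let $C$ be a completed algebraic closure of $K$. The letter $F$ denotes an algebraically closed field of characteristic $0$. An $R$-linear category is a small idempotent-complete $R$-linear stable $\infty$-category, and $\sT_B$ is its base change to $B$. We write $\K$ for non-connective $K$-theory and put
\[
V_i(-)=\pi_i\LK\K(-)[1/p].
\]
\end{notation}

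For a smooth projective variety, Thomason's theorem \cite{Th} identifies $V_i$ with a sum of $p$-adic \'etale cohomology groups. In the same way, Blanc's topological $K$-theory $\Ktop$, periodic cyclic homology $\HP$ and topological periodic homology $\TP$ correspond to Betti, de Rham and crystalline cohomology. All four invariants are defined for categories, and the classical comparison theorems are expected to extend.

\begin{conj}[Matsumoto {\cite[Conjecture 1.2]{M1}}]\label{conjM}
For a smooth proper $\sO_K$-linear category $\sT$ there is an isomorphism
\[
\pi_i\TP(\sT_k;\Z_p)\otimes_W\Bcry\simeq V_i(\sT_C)\otimes_{\Q_p}\Bcry
\]
compatible with $G_K$ and Frobenius.
\end{conj}

\begin{conj}[Lattice conjecture, Blanc \cite{Bla}]\label{conjB}
For a smooth proper $\bC$-linear category $\sT$, the Chern character $\Ktop_i(\sT)\otimes\bC\to\HP_i(\sT/\bC)$ is an isomorphism.
\end{conj}

Matsumoto \cite{M1} proves Conjecture~\ref{conjM} when $\sT_C$ has a geometric realization, that is, an admissible embedding into the perfect complexes on a scheme (cf.\ Orlov \cite{Orl}). For arbitrary $\sT$ he constructs a crystalline representation from topological cyclic homology. In \cite{M2}, using the refined invariants of Efimov and Scholze, he extends this to a de Rham comparison theorem. These general results do not show that any vector of the representation comes from $K$-theory. Conjecture~\ref{conjB} is known, among other cases, for schemes and finite-dimensional algebras \cite{Bla}, for proper connective dg algebras \cite{Kon}, and for many stacks \cite{Kh}.

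We treat the non-commutative projective schemes of Artin and Zhang \cite{AZ} in dimension two. For a graded algebra $A$, let $\qgr A$ be the category of finitely generated graded right $A$-modules modulo the finite-dimensional ones, and let $\sO(n)$ be the image of $A(n)$.

\begin{defn}\label{defsurf}
A \emph{smooth non-commutative projective surface} over $F$ is a category $\sT=D^b(\qgr A)$, where $A\neq F$ is a connected graded right noetherian domain generated in degree one, such that:
\begin{itemize}
\item[(a)] $\sT$ is smooth and proper;
\item[(b)] for each $E\in\qgr A$ we have $\Ext^{>0}(\sO(-n),E)=0$ for $n\gg0$;
\item[(c)] the Serre functor of $\sT$ is $\nu[2]$, where $\nu$ is $t$-exact.
\end{itemize}
\end{defn}

Condition (b) follows from the condition $\chi$ of \cite{AZ}. Connected smooth projective surfaces and the non-commutative projective planes are examples. Our results are the following.

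\begin{thm}\label{thmA}
Let $\sT$ be a smooth non-commutative projective surface over $F$. There are a smooth projective $F$-scheme $X$ and $K$-theory correspondences $a$ from $\perf(X)$ to $\sT$ and $b$ from $\sT$ to $\perf(X)$ such that $a$ is surjective and $b$ is injective on Hochschild homology.
\end{thm}

\begin{thm}\label{thmB}
Conjecture~\ref{conjB} holds for every smooth non-commutative projective surface $\sT$ over $\bC$. Moreover $\Ktop_i(\sT)/\mathrm{torsion}$ is finitely generated, and with the Hodge filtration of $\HP_i(\sT/\bC)$ it is a polarizable pure Hodge structure of weight $-i$.
\end{thm}

Let $V_i^{\mathrm{num}}(\sT_C)$ be the quotient of $V_i(\sT_C)$ by the radical of the Euler pairing $V_i(\sT_C)\times V_{-i}(\sT_C^{\op})\to V_0(C)=\Q_p$.

\begin{thm}\label{thmC}
Let $\sT$ be a smooth proper $\sO_K$-linear category such that $\sT_C$ is a smooth non-commutative projective surface.
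\begin{itemize}
\item[(1)] The representation $V_i^{\mathrm{num}}(\sT_C)$ is crystalline, and there is an isomorphism
\[
\pi_i\TP(\sT_k;\Z_p)\otimes_W\Bcry\simeq V^{\mathrm{num}}_i(\sT_C)\otimes_{\Q_p}\Bcry
\]
compatible with $G_K$ and Frobenius.
\item[(2)] There are a finite extension $K'/K$ and a smooth projective $K'$-scheme $X$ such that $V_i^{\mathrm{num}}(\sT_C)|_{G_{K'}}$ is a quotient of $\bigoplus_nH^{2n-i}_{\text{\rm\'et}}(X_C,\Q_p(n))$.
\item[(3)] Suppose given an isomorphism of fields $C\simeq\bC$. Then $\Ktop_i(\sT_\bC)\otimes\Q_p\simeq V_i^{\mathrm{num}}(\sT_C)$. If the $p$-primary torsion of $\Ktop_*(\sT_\bC)$ has bounded exponent, then Conjecture~\ref{conjM} holds for $\sT$.
\end{itemize}
\end{thm}

All three theorems hold, with the same proofs, for the categories with \emph{enough semiregular objects} of Definition~\ref{defenough}.

\begin{remark}
We do not prove either conjecture for all smooth proper categories. Even for surfaces our method is rational. It gives no control of the torsion in $\Ktop$, so we do not show that the radical in Theorem~\ref{thmC} vanishes. We also make no claim that a surface without geometric realization exists. The point is that the proofs need no such realization, no point modules, and no classification of the kind proposed by Artin \cite{Art}.
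\end{remark}

The difficulty is the following. Hochschild homology is the tangent space of $K$-theory by Dundas and McCarthy \cite{DM}, so it is seen by infinitesimal families of objects. Betti and \'etale classes, on the other hand, come from families over smooth varieties. Since moduli stacks of objects are singular, the two kinds of families could be unrelated. In sections~\ref{sec2} and~\ref{sec3} we move families of objects and flags, coherently, to smooth points of these stacks. In section~\ref{sec4} we deduce that the commutative part of the motive of $\sT$ carries all of its Hochschild homology, and we prove the theorems.

Killing the traceless part of $\Ext^2$ by generic modifications is a classical device on commutative surfaces \cite{Muk,OG,dJ}; here we need a version which works without points and in all simplicial degrees at once. Theorem~\ref{thmLKE} is modelled on the theorem of Bhatt and Lurie that connective $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}. The commutative part of a non-commutative motive appears in \cite{BRTV,M3}, and our weight argument follows the pattern of \cite{GS}. The essential external input in section~\ref{sec4} is the Atiyah duality theorem of Annala, Hoyois and Iwasa \cite{AHI}.

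\section{Semiregular objects on non-commutative surfaces}\label{sec2}

\subsection{Traces and obstructions}
Let $\sT$ be a smooth proper $F$-linear category with Serre functor $\nu[2]$, so that
\[
\Ext^i(E,E')^\vee=\Ext^{2-i}(E',\nu E).
\]
We write $\hom$ for mapping complexes. Put $H=\HH_{-2}(\sT/F)$ and $Z=H^\vee$. Then $Z$ is the space of homotopy classes of $F$-linear natural transformations $\mathrm{id}\to\nu$. Fix a projection $\HH(\sT/F)\to H[-2]$. For a connective commutative $F$-algebra $B$ and $E\in\sT_B$ we have the trace
\[
t_E:\hom(E,E)\to\HH(\sT_B/B)\to H\otimes_FB[-2].
\]
For $B=F$, the dual of $t_E:\Ext^2(E,E)\to H$ is the evaluation $z\mapsto z_E$.

\begin{defn}
An object $E\in\sT$ is \emph{semiregular} if $\Ext^{>2}(E,E)=0$ and $t_E:\Ext^2(E,E)\to H$ is bijective. (This is slightly stronger than the usual notion.)
\end{defn}

\begin{lemma}\label{lemcone}
Let $s:D\to E$ and $s':D'\to E'$ be morphisms in $\sT$ with cofibres $G$ and $G'$. Assume that $\Ext^{>0}(D,E')=0$ and that $\Ext^{>2}$ vanishes on the pairs $(E,E')$, $(D,D')$ and $(E,D')$. Then $\Ext^{>2}(G,G')=0$ and
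\[
\Ext^2(G,G')^\vee=\{(\phi:E'\to\nu E,\ \psi:D'\to\nu D)\mid \phi s'=\nu(s)\psi\}.
\]
If $s=s'$, then $z_G$ corresponds to $(z_E,z_D)$.
\end{lemma}
\begin{proof}
Let $\hom(s,s')$ be the mapping complex in the arrow category. There are fibre sequences
\begin{gather*}
\hom(s,s')\to\hom(E,E')\oplus\hom(D,D')\to\hom(D,E'),\\
\hom(E,D')\to\hom(s,s')\to\hom(G,G').
\end{gather*}
They give the vanishing, and they identify $\Ext^2(G,G')$ with the cokernel of
\[
\Ext^2(E,D')\to\Ext^2(E,E')\oplus\Ext^2(D,D'),\qquad\eta\mapsto(s'\eta,\eta s).
\]
Now dualize, letting $(\phi,\psi)$ act by $(\xi_E,\xi_D)\mapsto\langle\phi,\xi_E\rangle-\langle\psi,\xi_D\rangle$. The last assertion is the additivity of traces.
\end{proof}

\subsection{Categories with enough semiregular objects}
We index $t$-structures homologically.

\begin{defn}\label{defenough}
A smooth proper $F$-linear category $\sT$ has \emph{enough semiregular objects} if it has a bounded $t$-structure with noetherian heart $\sQ$, and a full subcategory $\sA\subset\sQ$ closed under subobjects and extensions, with the following two properties.

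(A) For each $X\in\sT_{\geq0}$ there are $P\in\sA$ with $\hom(P,X)$ connective and a map $P\to X$ which is an epimorphism on $\pi_0$.

(B) The nonzero objects of $\sA$ form an increasing union of classes $\sU_e$, closed under isomorphism. For each $e$ there is a sequence $(D_a)_{a\in\N}$ in $\sT$ such that, for all $a$ and all $E,E'\in\sU_e$:
\begin{itemize}
\item[(B1)] $\Ext^{>2}(E,E')=\Ext^{>2}(E,D_a)=\Ext^{>0}(D_a,E)=0$;
\item[(B2)] $D_a$ is semiregular, and $\Ext^{\geq2}(D_a,D_b)=0$ for $b\neq a$;
\item[(B3)] for each nonzero $\phi:E\to\nu E'$ there is $s:D_a\to E$ with $\phi s\neq0$;
\item[(B4)] for each $\phi:E\to\nu E$ there is $s:D_a\to E$ such that $z\mapsto z_Es$ is injective on $Z$, and such that $\phi s\notin Zs$ unless $\phi=z_E$ for some $z\in Z$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lemlin}
Let $U,U',Y$ be finite-dimensional vector spaces, let $\mu:U\times Y\to U'$ be bilinear without zero divisors, and let $\lambda:U\to U'$ be linear. The set of $u\neq0$ with $\lambda(u)\in\mu(u,Y)$ is closed in $U\smallsetminus0$. If it is all of $U\smallsetminus0$, then $\lambda=\mu(-,y)$ for some $y$.
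\end{lemma}
\begin{proof}
On $\PP(U)$, the map $\mu$ defines a subbundle $Y\otimes\sO(-1)\subset U'\otimes\sO$, and $\lambda$ defines a map $\sO(-1)\to U'\otimes\sO$. The locus where this map lands in the subbundle is closed. If it does so everywhere, it is given by a global section of $Y\otimes\sO$.
\end{proof}

\begin{prop}\label{propsurf}
A smooth non-commutative projective surface has enough semiregular objects.
\end{prop}
\begin{proof}
Put $\sQ=\qgr A$. By (c), $\Ext^{>2}$ vanishes on $\sQ$. Also $\dim A_1\geq2$, because $A=F[x]$ violates (c). Since $A_1\times A_m\to A_{m+1}$ has no zero divisors and $F$ is algebraically closed, $\dim A_m$ is strictly increasing.

\emph{Step 1: torsion-free objects.} Objects of $\sQ$ have a rank over the graded ring of fractions of $A$. Call an object torsion if its rank is zero, and let $\sA$ consist of the objects without nonzero torsion subobjects. Property (A) holds by (b), with $P=\sO(-n)^r$ for $n\gg0$.

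The torsion objects are exactly those whose Krull dimension is smaller than that of $\sO$. Indeed, an object of positive rank contains some $\sO(n)$. A torsion object is an iterated extension of quotients of twists of objects $\sO/x\sO$, with $x\neq0$ homogeneous, and all factors of the chain $\sO\supset x\sO\supset x^2\sO\supset\cdots$ are twists of $\sO/x\sO$. Hence $\nu$ preserves torsion objects and $\sA$. It also preserves the rank, which is the length in the quotient of $\sQ$ by torsion. In that quotient every object is a sum of copies of $\sO$.

We shall use two consequences. A composite of nonzero maps between torsion-free objects of rank one is nonzero. And if $0\neq x\in A_{j-i}$ and $g:\sO(j)\to E$ is a map to a torsion-free object with $gx=0$, then $g=0$.

\emph{Step 2: the space $Z$.} Since $\sT$ is a Verdier quotient of the category of bounded complexes in $\sQ$, and $\nu$ is $t$-exact, $Z$ is the space of ordinary natural transformations $\mathrm{id}\to\nu$ on $\sQ$. By taking free presentations of graded modules, we identify these with the families $(z_l:\sO(l)\to\nu\sO(l))_{l\in\Z}$ commuting with the homogeneous elements of $A$.

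Let $Z_{[i,j]}$ be the space of such families indexed by $i\leq l\leq j$. Restriction to a nonempty subinterval is injective by Step 1. The dimension of $Z_{[i,j]}$ depends only on $j-i$, because the Serre functor commutes with the twist. So this dimension stabilizes, and there is $m_0$ such that $Z\to Z_{[0,m]}$ is bijective for $m\geq m_0$. A nonzero $z\in Z$ is nonzero on $\sO$, hence is an isomorphism modulo torsion on every object. Therefore
\begin{equation}\label{eqzinj}
z_E\text{ is a monomorphism for }0\neq z\in Z,\ E\in\sA.
\end{equation}

Let $m\geq m_0$, and suppose that $\psi:\sO\to\nu\sO$ and $\phi:\sO(m)\to\nu\sO(m)$ satisfy $\phi x=\nu(x)\psi$ for all $x\in A_m$. Then $(\psi,\phi)$ comes from $Z$. Indeed, for $0<l<m$ the object $\sO(l)$ is the image of $\sO\otimes A_l\to\sO(m)\otimes A_{m-l}^\vee$. So $(\psi,\phi)$ induces a map $z_l$ with $z_lx=\nu(x)\psi$ for $x\in A_l$. As $\sO\otimes A_l\to\sO(l)$ is an epimorphism, the $z_l$ form an element of $Z_{[0,m]}$.

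\emph{Step 3: the objects $D_f$.} Put $h=\dim\Hom(\sO,\nu\sO)$ and $v=h+2$. Choose $m\geq m_0$ with $\Ext^{>0}(\sO,\sO(m))=0$ and $\dim A_m>(v^2+1)h$. For $f\in(A_m\smallsetminus0)^v$ put
\[
D_f=\fib(f:\sO^v\to\sO(m)).
\]
By Lemma~\ref{lemcone}, $\Ext^{>2}(D_f,D_g)=0$, and $\Ext^2(D_f,D_g)^\vee$ is the space of solutions of
\begin{equation}\label{eqfg}
\phi g_j=\sum_i\nu(f_i)\psi_{ij}\qquad(1\leq j\leq v).
\end{equation}
Here $\phi:\sO(m)\to\nu\sO(m)$ and $\psi_{ij}:\sO\to\nu\sO$, so $(\phi,\psi)$ ranges over a space of dimension $(v^2+1)h$.

For fixed $(\phi,\psi)\neq0$, the equations \eqref{eqfg} impose at least $\dim A_m$ independent linear conditions on $(f,g)$, by Step 1. Thus $\Ext^2(D_f,D_g)=0$ for a general pair $(f,g)$.

Now take $g=f$ general. The same count, applied to the variable $f_i$ in the $j$-th equation, shows that every solution has $\psi_{ij}=0$ for $i\neq j$. Then each $f_j$ lies in
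\[
\Sigma_\phi=\{x\in A_m\smallsetminus0\mid\phi x\in\nu(x)\Hom(\sO,\nu\sO)\},
\]
which is closed in $A_m\smallsetminus 0$ by Lemma~\ref{lemlin}. The union of the sets $\Sigma_\phi^v$, over those $\phi$ for which $\Sigma_\phi$ is a proper subset, has codimension at least $v-h>0$. Hence $\Sigma_\phi=A_m\smallsetminus0$ for every solution. By Lemma~\ref{lemlin} and Step 2, the solution comes from a unique element of $Z$. So $D_f$ is semiregular.

By successive general choices we obtain a sequence $(f^{(a)})_{a\in\N}$ for which the objects $D_{f^{(a)}}$ satisfy (B2).

\emph{Step 4: property (B).} Let $\sU_e$ consist of the nonzero $E\in\sA$ such that, for all $l\geq e-m$, we have $\Ext^{>0}(\sO(-l),E)=0$ and $E$ is a quotient of a sum of copies of $\sO(-l)$. These classes exhaust the nonzero objects of $\sA$. Put $D_a=D_{f^{(a)}}(-e)$. Condition (B2) is invariant under autoequivalences.

For any $Y$, the complex $\hom(D_a,Y)$ is the cofibre of
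\[
\hom(\sO(m-e),Y)\to\hom(\sO(-e),Y)^v.
\]
For $Y\in\sU_e$ it is connective. For $Y$ torsion-free it has no cohomology in negative degrees, by Step 1. Taking $Y=\nu E$ and using Serre duality, we get (B1).

Let $\mathrm{pr}:D_a\to\sO(-e)$ be the first projection. For torsion-free $Y$, the map $\mathrm{pr}^*:\Hom(\sO(-e),Y)\to\Hom(D_a,Y)$ is injective: an equality $(u,0,\dots,0)=(gf_1,\dots,gf_v)$ forces $gf_2=0$, so $g=0$. It therefore suffices to check (B3) and (B4) with $\sO(-e)$ in place of $D_a$. Then (B3) holds because maps from $\sO(-e)$ generate $E$. For (B4), combine this with \eqref{eqzinj} and Lemma~\ref{lemlin}.
\end{proof}

\section{The comparison between $K$-theory and its left Kan extension}\label{sec3}

\subsection{Square-zero extensions}
For a commutative $F$-algebra $R$ and $q\geq2$, put $R_q=R\oplus R[q]$. For a stable category $\sC$, let $\End(\sC,[n])$ be the category of pairs $(E,\xi:E\to E[n])$. We use the following form of the theorem of Dundas and McCarthy.

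\begin{thm}[\cite{DM}; see \cite{Ras,HNS} for stable categories]\label{thmDM}
There is an equivalence $\perf(R_q)\simeq\End(\perf(R),[q+1])$. For a stable category $\sC$ there is a natural trace from the reduced connective $K$-theory of $\End(\sC,[n])$ to $\THH(\sC)[n]$. It sends $(E,\xi)$ to the image of $\xi$ under $\hom(E,E)[n]\to\THH(\sC)[n]$, and it becomes an equivalence after applying $\colim_n\Omega^n$.
\end{thm}

If $\sT$ is smooth and proper, then $\sT\otimes_F-$ is the functor $\mathrm{Fun}_F(\sT^{\op},-)$. Hence $\sT_{R_q}\simeq\End(\sT_R,[q+1])$. Write $\sK(B)$ for the connective $K$-theory of $\sT_B$. The trace gives a map
\[
\theta:\sK(R_q)\to\sK(R_q)/\sK(R)\to\HH(\sT_R/R)[q+1]\to H\otimes_FR[q-1].
\]
On the space $\Omega^\infty\hom(E,E)[q+1]$ of lifts of an object $E\in\sT_R$, it is induced by $t_E$.

Let $\Loc$ be the $\infty$-category of connective commutative $F$-algebras $B$ such that $\pi_0B$ is henselian local with residue field $F$. The \emph{closed fibre} of an object over $B$ is its base change to $F$. Let $\Locsm\subset\Loc$ consist of the henselizations of smooth $F$-schemes at closed points. For a functor $\sF$ on $\Loc$ with values in spaces or spectra, put
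\[
L\sF(B)=\colim_{R\to B,\ R\in\Locsm}\sF(R).
\]
We record three formal facts.
\begin{itemize}
\item[(L1)] $L$ commutes with colimits. The index category has finite coproducts, so it is sifted. Thus $L$ also fixes constant functors, and commutes with finite products and with $\Omega^\infty$ on connective spectra.
\item[(L2)] For a smooth scheme $U$ we have $U(B)=\coprod_{u\in U(F)}\Map(\sO_{U,u}^h,B)$, so $LU=U$. By passing to colimits, the left Kan extension of any presheaf on smooth schemes agrees on $\Loc$ with $L$ applied to its stalks.
\item[(L3)] If $\sF$ takes values in connective spectra and $R\in\Locsm$, then $L\sF(R_q)/\sF(R)$ is $q$-connective. It is enough to check this for $\sF=\Sigma^\infty_+\Map(P,-)$ with $P\in\Locsm$, where the fibres of $\Map(P,R_q)\to\Map(P,R)$ are $(q-1)$-connected.
\end{itemize}

The rest of this section proves the following.

\begin{thm}\label{thmLKE}
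Suppose that $\sT$ has enough semiregular objects. For $R\in\Locsm$ and $q\geq2$ there is a fibre sequence
\[
L\sK(R_q)\to\sK(R_q)\xrightarrow{\ \theta\ }H\otimes_FR[q-1].
\]
\end{thm}

\subsection{Stacks with a constant obstruction space}

\begin{lemma}\label{lemsmooth}
Let $\sN$ be a locally geometric derived stack, locally of finite presentation over $F$, with tangent complex $\bT$. Let $H'$ be a finite-dimensional vector space and let $t:\bT\to H'\otimes\sO[-1]$ be a map. Fix a set of components of $\sN(F)$ at which $\fib(t)$ is connective. For $B\in\Loc$, let $\sN^\circ(B)\subset\sN(B)$ consist of the points whose closed fibre lies in this set.

Then for $R\in\Locsm$, the map $L\sN^\circ(R_q)\to\sN^\circ(R_q)$ induces on the fibres over $y\in\sN^\circ(R)$ the map
\[
\Omega^\infty(\fib(t)_y[q])\to\Omega^\infty(\bT_y[q]).
\]
\end{lemma}
\begin{proof}
Passing to an open substack, we may assume that $\fib(t)$ is connective everywhere. Let $U\to\sN$ be a smooth affine chart, and let $V$ be the fibre of $\bT_U\to H'\otimes\sO[-1]$. It is connective, being an extension of $\fib(t)$ by $\bT_{U/\sN}$. Its dual is the cofibre of $H'^\vee\otimes\sO[1]\to\mathbb{L}_U$, so it is connective too. Thus $V$ is a vector bundle, and on the classical truncation $\Omega^1_{U^{\mathrm{cl}}}=\pi_0V^\vee$ is locally free. In characteristic $0$ this implies that $U^{\mathrm{cl}}$ is smooth. Hence $\sN^{\mathrm{cl}}$ is smooth, with tangent complex $\fib(t)$.

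The stacks $\sN^{\mathrm{cl}}$ and $\sN$ agree on $\Locsm$. Moreover every smooth stack $\sN'$ satisfies $L\sN'=\sN'$ on $\Loc$. For schemes this is (L2). In general a smooth atlas is surjective on $B$-points, because $B$ is strictly henselian. So $\sN'(B)$ is the realization of the $B$-points of the \v{C}ech nerve, and we conclude by induction on the level of geometricity.

Thus $L\sN=\sN^{\mathrm{cl}}$ on $\Loc$. This equivalence respects the decomposition of both sides by $\pi_0\sN(F)$. The description of the fibres is the defining property of tangent complexes.
\end{proof}

\subsection{Modifications of flags}
From now on $\sT\neq0$ has enough semiregular objects. A \emph{flag} is an object $X$ of Waldhausen's category $S_n\sT_B$. We write $X_{ij}$, $0\leq i\leq j\leq n$, for its subquotients.

Call a flag $X\in S_n\sT$ \emph{good} if each $X_{ij}$ with $i<j$ is semiregular, and $\Ext^{\geq2}(X_{lm},X_{ij})=0$ whenever $i<j\leq l<m$. Faces of good flags are good. The fibre of $\hom(X,X)\to\bigoplus_i\hom(X_{i-1,i},X_{i-1,i})$ is an iterated extension of the complexes $\hom(X_{l-1,l},X_{i-1,i})$ with $l>i$. So for a good flag, the traces of the graded pieces give a map
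\begin{equation}\label{eqgood}
\hom(X,X)[1]\to H^{\oplus n}[-1]\quad\text{with connective fibre.}
\end{equation}

Fix $e$ and a sequence $(D_a)$ as in Definition~\ref{defenough}. For $B\in\Loc$, let $\sS^e_n(B)$ be the space of flags $X\in S_n\sT_B$ such that every $X_{ij}$ with $i<j$ has closed fibre in $\sU_e$. This is a semi-simplicial space.

Put $\sD=\bigoplus_{a\in\N}\perf(F)$, and let $\iota:\sD\to\sT\to\sT_B$ send the $a$-th copy of $F$ to $D_a\otimes B$. The category $\sD$ does not depend on $B$. Call an object of $S_n\sD$, or of $S_nS_r\sD$, \emph{standard} if all its entries are concentrated in degree $0$ and have dimension at most one in each summand.

A \emph{modification} $\sigma$ of $X\in\sS_n^e(B)$ is a standard $V\in S_n\sD$ with a map $\iota V\to X$. We write $X^\sigma$ for its cofibre. After choosing bases, $\sigma$ consists of a finite set $I\subset\N$ of \emph{labels} and, for each $a\in I$, a level $l(a)\in\{1,\dots,n\}$ and a map $s_a:D_a\otimes B\to X_{0,l(a)}$. Put $I_{ij}=\{a\in I\mid i<l(a)\leq j\}$, and let $s_a^{ij}$ be the induced map to $X_{ij}$ for $a\in I_{ij}$. Then
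\[
X^\sigma_{ij}=\cofib\Bigl(\bigoplus_{a\in I_{ij}}D_a\otimes B\to X_{ij}\Bigr).
\]

\begin{defn}
A modification is \emph{separating} if the following hold on the closed fibre, for all $i<j$.
\begin{itemize}
\item[(S0)] For each $a\in I_{ij}$, the map $z\mapsto zs_a^{ij}$ is injective on $Z$.
\item[(S1)] If $j\leq l<m$ and $\phi:X_{ij}\to\nu X_{lm}$ satisfies $\phi s_a^{ij}=0$ for all $a\in I_{ij}$, then $\phi=0$.
\item[(S2)] If $\phi:X_{ij}\to\nu X_{ij}$ satisfies $\phi s_a^{ij}\in Zs_a^{ij}$ for all $a\in I_{ij}$, then $\phi$ comes from $Z$.
\end{itemize}
Let $P(X)$ be the $\infty$-category of separating modifications of $X$. Its morphisms are the maps $V\to V'$ over $X$ with standard cofibre.
\end{defn}

These conditions are preserved by the face maps of $S_\bullet$.

\begin{lemma}[Moving lemma]\label{lemmove}
Let $X\in\sS_n^e(B)$.
\begin{itemize}
\item[(1)] If $\sigma$ is separating, then the closed fibre $Y$ of $X^\sigma$ is good. Moreover $\Ext^{>0}(D_b,Y_{ij})=0$ for all $i,j$ whenever $b$ is not a label of $\sigma$.
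\item[(2)] The $\infty$-category $P(X)$ is weakly contractible.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We may take $B=F$. The last assertion follows from (B1) and (B2). These conditions also allow us to apply Lemma~\ref{lemcone} to any two subquotients of $Y$, so $\Ext^{>2}$ vanishes between them.

For $j\leq l$, the sets $I_{ij}$ and $I_{lm}$ are disjoint. So an element $(\phi,\psi)$ of $\Ext^2(Y_{lm},Y_{ij})^\vee$ has $\psi=0$ by (B2), and then $\phi=0$ by (S1).

By (B2), an element of $\Ext^2(Y_{ij},Y_{ij})^\vee$ is a tuple $(\phi,(z_a)_{a\in I_{ij}})$ with $z_a\in Z$ and $\phi s_a^{ij}=z_as_a^{ij}$. By (S2), $\phi$ comes from some $z\in Z$, which is unique by (B4). By (S0), $z_a=z$ for all $a$. Thus $Y_{ij}$ is semiregular.

(2) We first construct a separating modification $\tau$ whose labels are all at least a given number $c$. The perfect $B$-module $\hom(D_a\otimes B,X_{0j})$ has connective closed fibre, so it is connective by Nakayama's lemma. Maps from $D_a$ therefore lift from the closed fibre, and for this construction we may take $B=F$.

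Fix a label $a$ and a level $j$. For $i<j\leq j'$, the map $\Hom(D_a,X_{0j})\to\Hom(D_a,X_{ij})$ is surjective, and the map $\Hom(D_a,\nu X_{ij})\to\Hom(D_a,\nu X_{ij'})$ is injective. Both facts follow from (B1); the second uses $\Ext^{-1}(D_a,\nu X_{jj'})=\Ext^3(X_{jj'},D_a)^\vee=0$. By (B4), the maps $s\in\Hom(D_a,X_{0j})$ which satisfy every instance of (S0) thus form a dense open subset.

Start with the empty modification. Suppose that some $\phi$ violates (S1) or (S2) for the pair $(i,j)$. By (B3) or (B4), a general $s$ of level $j$ with a new label satisfies (S0) and has $\phi s^{ij}\neq0$, respectively $\phi s^{ij}\notin Zs^{ij}$. Adding $s$ strictly decreases one of the finitely many finite-dimensional spaces of maps $\phi$ occurring in (S1) and (S2). After finitely many steps we obtain $\tau$.

Now let $P_{<c}\subset P(X)$ be the full subcategory of modifications with all labels smaller than $c$. For $\sigma\in P_{<c}$, the sum $\sigma\oplus\tau$ is separating. The natural maps $\sigma\to\sigma\oplus\tau\leftarrow\tau$ show that the inclusion $P_{<c}\to P(X)$ is null-homotopic. Since $P(X)$ is nonempty and is the union of the $P_{<c}$, it is weakly contractible.
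\end{proof}

\subsection{The proof of Theorem~\ref{thmLKE}}
For $B\in\Loc$, let $\sA_B\subset\sT_B$ consist of the objects with closed fibre in $\sA$. It is closed under extensions, so it is an exact $\infty$-category.

\begin{lemma}\label{lemheart}
The connective $K$-theory of $\sA_B$ is $\sK(B)$.
\end{lemma}
\begin{proof}
We use Saunier's resolution theorem \cite{Sau}, which says the following. Let $\sC$ be a stable category with full subcategories $\sC_{\geq0}$ and $\sC_{\leq0}$, both closed under extensions, the first closed under finite colimits and the second under finite limits. Suppose that each object lies in a shift of $\sC_{\geq0}$ and in a shift of $\sC_{\leq0}$. Suppose also that each $X$ admits a map $Y\to X$ with $Y\in\sC_{\leq0}$ and cofibre in $\sC_{\geq0}[1]$. Then $\sC_{\geq0}\cap\sC_{\leq0}\to\sC$ is an equivalence on connective $K$-theory.

Take $\sC=\sT_B$. Let $\sC_{\geq0}$ consist of the objects with closed fibre in $\sT_{\geq0}$. Let $\sC_{\leq0}$ consist of those whose closed fibre lies in $\sT_{\leq0}$ and has $\pi_0$ in $\sA$. Only the existence of $Y$ needs proof. Let $X\in\sC_{\geq0}[-j]$ with $j\geq0$. By (A) and Nakayama's lemma there is a map $P\otimes B[-j]\to X$, with $P\in\sA$, whose cofibre lies in $\sC_{\geq0}[1-j]$. Repeating this until the cofibre lies in $\sC_{\geq0}[1]$ produces $Y$.
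\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLKE}]
Put $\ol\sK(B)=\sK(B)/\sK(F)$, so that $\sK=\sK(F)\oplus\ol\sK$ on $\Loc$. Put
\[
\sB_n(B)=\Omega^\infty\ol\sK(B)^{\oplus n}.
\]
By additivity this is the space of the connective $K$-theory of $S_n\sT_B$ modulo that of $S_n\sT$, and $\sB_\bullet$ is the bar construction. The map $\theta$ factors through $\ol\sK(R_q)$. By (L3) it is null on $L\ol\sK(R_q)$, and we fix a null-homotopy. Put $G=\Omega^\infty(H\otimes R[q-1])$, which is connected.

For a semi-simplicial functor $\sE_\bullet$ from $\Loc$ to spaces with a map to $\sB_\bullet$, put
\[
\sE_n^{\mathrm{red}}=\fib\bigl(\sE_n(R_q)\to\sB_n(R_q)\xrightarrow{\theta}G^n\bigr).
\]
The null-homotopy gives a map $L\sE_\bullet(R_q)\to\sE^{\mathrm{red}}_\bullet$. Let $\rho(\sE)$ be the relative integral homology of the induced map of realizations. For $\sE=\sB$, that map is $\Omega^\infty\Sigma$ applied to the map of connective spectra
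\[
L\ol\sK(R_q)\to\fib\bigl(\theta:\ol\sK(R_q)\to H\otimes R[q-1]\bigr).
\]
A homology equivalence of connected infinite loop spaces is an equivalence. So it suffices to prove that $\rho(\sB)=0$.

\emph{Step 1: the map $\colim_e\rho(\sS^e)\to\rho(\sB)$ is surjective.} Consider the simplicial functor $\sS_n(B)=(S_n\sA_B)^\simeq$. By Lemma~\ref{lemheart}, its realization is $\Omega^\infty\Sigma\sK$. The spaces $G^n$ are connected, so realization preserves the fibre sequences defining $\sS^{\mathrm{red}}_\bullet$ \cite[Theorem B.4]{BF}. Thus the pair defining $\rho(\sS)$ is the product of the pair defining $\rho(\sB)$ with $\Omega^\infty\Sigma\sK(F)$. In particular $\rho(\sS)\to\rho(\sB)$ is surjective.

To remove the zero subquotients we use Segal's unravelling \cite{Seg}. Let $J_n$ be the set of sequences $c_0<\dots<c_n$ in $\N$. For every simplicial space $Y$, the projection $Y\times J\to Y$ is an equivalence on semi-simplicial realizations. Indeed, both sides preserve colimits in $Y$. For $Y=\Delta^r$, the source consists of the strict chains of the directed poset $[r]\times\N$, in which $(i,c)<(i',c')$ means $i\leq i'$ and $c<c'$. Hence $\rho(\sS\times J)=\rho(\sS)$.

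Choose $0\neq P\in\sA$. Add to a flag $X$ the constant flag with subquotients $P^{c_j-c_i}$. This defines a map $\sS\times J\to\bigcup_e\sS^e$. It lies over $\sB$, because constant flags map to zero in $\sB$. This proves the claim.

\emph{Step 2: each map $\rho(\sS^e)\to\rho(\sB)$ is zero.} Let $\sW_r(B)$ be the stable category of sequences $X^0\to\dots\to X^r$ in $\sT_B$, together with $V\in S_r\sD$ and an identification of $(X^{u'}/X^u)_{u\leq u'}$ with $\iota V[1]$ in $S_r\sT_B$. This is Waldhausen's relative $S$-construction, and it is simplicial in $r$. An object is equivalently a triple
\begin{equation}\label{eqtriple}
(X^0,\ V,\ \iota V_{0r}\to X^0).
\end{equation}
By additivity, the connective $K$-theory of $\sW_r(B)$ modulo that of $\sW_r(F)$ is constant in $r$, with value $\ol\sK(B)$. So we have a bisimplicial map $(S_n\sW_r)^\simeq\to\sB_n$ whose target is constant in $r$.

Let $\sY_{n,r}\subset(S_n\sW_r)^\simeq$ be the union of the components where $V$ is standard and the following hold on the closed fibre, for every $u$:
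\begin{itemize}
\item the flag $X^u$ is good;
\item $\Ext^{>0}(D_a,X^u_{ij})=0$ for all $i,j$ and all labels $a$ of $V_{ur}$.
\end{itemize}
Let $\sX_{n,r}\subset(S_n\sW_{r+1})^\simeq$ be the union of the components where $V$ is standard, $X^0\in\sS_n^e$, and $\iota V_{0u}\to X^0$ is separating for $1\leq u\leq r+1$. Both are semi-simplicial in $n$ and simplicial in $r$; for $\sX$ the vertex $0$ is kept fixed. Write $\sX_n$ and $\sY_n$ for their realizations in $r$.

Retaining $X^0$, respectively forgetting it, gives maps
\[
\sS^e_\bullet\longleftarrow\sX_\bullet\longrightarrow\sY_\bullet
\]
over $\sB_\bullet$. The second map is defined by Lemma~\ref{lemmove}(1). The fibre of the first over a flag $X$ is the classifying space of $P(X)$. So the first map is an equivalence of functors on $\Loc$, by Lemma~\ref{lemmove}(2). It remains to show that $\rho(\sY)=0$. Since $G^n$ does not depend on $r$, it is enough to show that each map
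\begin{equation}\label{eqY}
L\sY_{n,r}(R_q)\to\sY_{n,r}^{\mathrm{red}}
\end{equation}
is an equivalence.

The space of standard $V$ does not depend on $B$, so we may fix $V$. The triples \eqref{eqtriple} then form a derived stack $\sN$ over the moduli stack of objects of the smooth proper category $S_n\sT$. The latter is locally geometric and locally of finite presentation, with tangent complex $\hom(X^0,X^0)[1]$, by To\"en and Vaqui\'e \cite{TV}. Over it, $\sN$ is the linear stack of the perfect complex $\bigoplus_a\hom(D_a,X^0_{0,l(a)})$, and this complex is connective at the points of $\sY_{n,r}$. By \eqref{eqgood}, the traces of the graded pieces of $X^0$ define a map $t:\bT_\sN\to H^{\oplus n}\otimes\sO[-1]$ with connective fibre at these points.

Now Lemma~\ref{lemsmooth} applies. Over each $R$-point $y$, the source of \eqref{eqY} is the $(q-1)$-connected cover of $\Omega^\infty(\bT_y[q])$. The map from $\Omega^\infty(\bT_y[q])$ to $G^n$ is induced by $t$, so its fibre is the same cover. Hence \eqref{eqY} is an equivalence.

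Steps 1 and 2 together give $\rho(\sB)=0$.
\end{proof}

\section{Commutative motives and crystalline representations}\label{sec4}

\subsection{The commutative part of a motive}
Let $U$ be the universal finitary localizing invariant of $F$-linear categories, with target $\Mot_F$ \cite{BGT,HSS}. It is symmetric monoidal. For $\sT$ smooth and proper, $U(\sT)$ is compact and dualizable with dual $U(\sT^{\op})$, and it corepresents $\K(U(\sT^{\op})\otimes-)$. The invariants $\K$, $\Ktop$, and $\HH$ with its circle action extend to colimit-preserving functors on motives. Therefore $\HP$, $V_i$ and the Chern character are defined on motives too.

Write $U(X)=U(\perf(X))$. Let $\sG\subset\Mot_F$ be the localizing subcategory generated by the $U(X)$ with $X$ smooth and projective. The inclusion of $\sG$ has a right adjoint. We denote its counit at $U(\sT)$ by
\[
M\to U(\sT).
\]

\begin{prop}\label{propnoeth}
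Let $\sT$ be smooth and proper, with a bounded $t$-structure whose heart $\sQ$ is noetherian. For every smooth $F$-scheme $X$ of finite type, the spectrum $\K(\sT\otimes\perf(X))$ is connective, and the map $\K(M\otimes U(X))\to\K(\sT\otimes\perf(X))$ is an equivalence.
\end{prop}
\begin{proof}
Let $R$ be a smooth $F$-algebra. The $t$-structure extends to $\Ind(\sT)$, and then to its category of $R$-modules $\Ind(\sT_R)$. The heart of the latter consists of the $R$-modules in $\Ind(\sQ)$. By the Hilbert basis theorem, the objects $E\otimes R$ with $E\in\sQ$ are noetherian generators of this heart. Let $\sQ_R$ be its subcategory of noetherian objects.

The groups $\Ext^i(E,E')$ between objects of the heart vanish for all $i$ beyond a uniform bound. Indeed, let $G$ be a generator of $\sT$. Since $\sT$ and $R$ are smooth, $\hom(E,E')$ is obtained from $\hom_F(\hom(G,E),\hom(G,E'))$ by a fixed finite sequence of shifts, cofibres and retracts. The complexes $\hom(G,E)$ are uniformly bounded, which proves the claim.

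It follows that each object of $\sQ_R$ is a retract of a truncation of a resolution by objects $E\otimes R$, so it is compact. Hence $\sT_R$ has a bounded $t$-structure with noetherian heart $\sQ_R$. For such a category, non-connective $K$-theory is the connective $K$-theory of the heart \cite[Theorems 1.2 and 1.3]{AGH}.

The same applies to the subcategory of $\sT_R$ supported on a smooth closed subscheme $\Spec R/I$. Its heart consists of the $I$-power torsion objects of $\sQ_R$. By Quillen's d\'evissage and Zariski descent, the functor $E=\K(\sT\otimes\perf(-))$ therefore has Gysin fibre sequences
\[
E(Y)\to E(X)\to E(X\smallsetminus Y)
\]
for smooth closed $Y\subset X$. Stratifying $X$ by smooth affine schemes gives the connectivity.

The functor $\K(M\otimes U(-))$ has compatible Gysin sequences, because this is true for the generators of $\sG$. The comparison map is an equivalence for projective $X$, by the definition of $M$ and the self-duality of $U(X)$. Resolution of singularities and induction on the dimension give the general case.
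\end{proof}

\subsection{The comparison between $\HH(M)$ and $\HH(\sT)$}

\begin{thm}\label{thmHH}
If $\sT$ has enough semiregular objects, then $\HH(M/F)\to\HH(\sT/F)$ is an equivalence.
\end{thm}
\begin{proof}
Let $S$ be $\Spec F$ or $\Spec F_q$ with $q\geq2$. We work with hypercomplete \'etale sheaves of rational spectra on smooth $S$-schemes of finite presentation. For $N\in\Mot_F$, the presheaf
\[
\K^S_N:X\mapsto\K(N\otimes U(X))_\Q
\]
is such a sheaf, as is any rational localizing invariant on these schemes \cite{CM}. It is a module over the connective sheaf $\K^S$ of rational $K$-theory.

Let $\beta$ be the Bott class in the reduced $\K_0$ of the pointed scheme $\PP^1$. Let $\sH(S)$ be the category of $\K^S$-modules $E$ which send blow-up squares with smooth centre to cartesian squares, and for which $\beta:E\to\underline{\Hom}(\PP^1,E)$ is an equivalence. It is a symmetric monoidal localization of the category of all $\K^S$-modules. By the blow-up and projective bundle formulas it contains every $\K_N^S$, and its unit is $\K^S$.

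\emph{Step 1: the localization kills every module which is bounded above.} Such a module is a colimit of bounded ones, so we may assume that it has a single homotopy sheaf. Then it is a module over $\pi_0\K^S=\Q$, and $\beta$ acts on it by zero because $\beta$ has rank zero. But $\beta$ becomes invertible in $\sH(S)$.

\emph{Step 2: base change.} Let $\pi:S=\Spec F_q\to\Spec F$, and let $\pi^{-1}$ be the pullback of sheaves. The henselization of a smooth $S$-scheme at a closed point has the form $R_q$ with $R\in\Locsm$. By (L2), the stalk of $\pi^{-1}\sF$ there is $L\sF(R_q)$. These stalks detect equivalences. Connective $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}, so $\pi^{-1}\K^F=\K^S$. We obtain a colimit-preserving symmetric monoidal functor $\pi^*:\sH(\Spec F)\to\sH(S)$ and a natural map
\begin{equation}\label{eqbc}
\pi^*\K^F_N\to\K^S_N.
\end{equation}

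The map \eqref{eqbc} is an equivalence for $N=U(\sT)$. Indeed, by Theorem~\ref{thmLKE} the cofibre of $\pi^{-1}\K_N^F\to\K_N^S$ has no homotopy sheaves in degrees $\geq q$, and Step 1 applies.

It is also an equivalence for $N\in\sG$. Both sides preserve colimits, so we may take $N=U(X)$ with $X$ smooth and projective. Annala, Hoyois and Iwasa \cite{AHI} prove that $X$ is dualizable in the category obtained from Nisnevich sheaves of spectra by imposing smooth blow-up excision and inverting $\PP^1$; no $\mathbb{A}^1$-invariance is imposed. That category has a symmetric monoidal functor to $\sH(\Spec F)$. Hence the free object on $X$ in $\sH(\Spec F)$ is dualizable, and its dual is $\K_N^F$. The functor $\pi^*$ sends this dual to the dual of the free object on $X\times S$, which is $\K^S_N$.

By Proposition~\ref{propnoeth}, $\K_M^F\simeq\K^F_{U(\sT)}$. Applying $\pi^*$ and evaluating on $S$, we get
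\begin{equation}\label{eqKq}
\K(M\otimes U(\Spec F_q))_\Q\simeq\K(\sT_{F_q})_\Q\qquad(q\geq2).
\end{equation}

\emph{Step 3: the derivative.} For an $F$-linear category $\sC$, compose the functor $\sC_{F_q}\to\End(\sC,[q+1])$ with the trace of Theorem~\ref{thmDM}. The target $\THH(\sC)=\HH(\sC/\Q)$ is a localizing invariant, so this map extends to non-connective $K$-theory, and hence to motives. We obtain a natural map of colimit-preserving functors
\[
\colim_q\Omega^{q+1}\bigl(\K(N\otimes U(\Spec F_q))/\K(N)\bigr)_\Q\to\HH(N/\Q).
\]
By Theorem~\ref{thmDM} it is an equivalence on smooth proper categories, and therefore also on $M$. Now \eqref{eqKq} gives $\HH(M/\Q)\simeq\HH(\sT/\Q)$. Tensoring with $F$ over $\HH(F/\Q)$ finishes the proof.
\end{proof}

\subsection{Weights}
A \emph{finite cell motive} is a motive $N$ with a finite filtration whose graded pieces have the form $N_j/N_{j-1}=U(X_j)[j]$, with $X_j$ smooth and projective. The mapping spectra $\K(X\times Y)$ between the $U(X)$ are connective. By cellular approximation, finite cell motives are therefore closed under cofibres.

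In what follows, $\HH$ and $\HP$ are taken over $F$. Dimensions and ranks refer to the total spaces $\bigoplus_i\HH_i$, $\HP_0\oplus\HP_1$ and $V_0\oplus V_1$.

\begin{lemma}\label{lemweights}
For a finite cell motive $N$ we have $\dim\HH(N)=\dim\HP(N)=\dim V(N)$. A morphism of finite cell motives has the same rank on $\HH$, on $\HP$ and on $V$.
\end{lemma}
\begin{proof}
The second assertion follows from the first, applied to the source, the target and the cofibre.

The filtered motive $N$ is defined over a finitely generated subfield $F_0$. The three dimensions are unchanged by extension of algebraically closed fields, since the corresponding base change maps are equivalences on the cells. So we may take $F=\bC$. The maps $\Ktop\otimes\bC\to\HP$ and $\LK\K\to(\Ktop)^\wedge_p$ are equivalences on the cells \cite{Bla,Th}, and hence on $N$. Thus $\dim\HP(N)=\dim V(N)$.

The filtration gives a spectral sequence
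\[
E^1_{j,i}=V_i(X_j)\Longrightarrow V_{i+j}(N),
\]
equivariant for the absolute Galois group of $F_0$. By \cite{Th}, $V_i(X_j)=\bigoplus_nH_{\text{\'et}}^{2n-i}(X_j,\Q_p(n))$, which is pure of weight $-i$ by \cite{Del}. So the spectral sequence degenerates at $E^2$.

The differential $d^1$ is given by $K$-theory correspondences. These act on $\Ktop_i(X_j)$ as morphisms of pure Hodge structures, and the associated graded of the Hodge filtration is Hochschild homology. They therefore have the same rank on $V$ and on $\HH$. The analogous spectral sequence for $\HH$ now gives $\dim\HH(N)\leq\dim V(N)$. Finally, $\dim\HP(N)\leq\dim\HH(N)$ by the Tate spectral sequence.
\end{proof}

\subsection{The proofs of the main theorems}
By Proposition~\ref{propsurf}, it suffices to treat categories with enough semiregular objects. For such a category $\sT$ over $F$, put $d=\dim\HH(\sT)$.

By Proposition~\ref{propnoeth}, the mapping spectra from the $U(X)$ to $M$ are connective. So $M$ is a filtered colimit of finite cell motives $N_\alpha$ whose cells have degrees $j\geq0$. By Theorem~\ref{thmHH},
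\begin{equation}\label{eqcolim}
\colim_\alpha\HH_*(N_\alpha)=\HH_*(\sT).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $N=N_\alpha$ such that $\HH_*(N)\to\HH_*(\sT)$ is surjective, and let $U(X)$ be its cell of degree $0$. Passage to opposite categories induces an exact involution of $\Mot_F$ which preserves Hochschild homology and the motives of schemes. So $N^{\op}\to U(\sT^{\op})$ is surjective on $\HH$. Its dual
\[
U(\sT)\to N':=(N^{\op})^\vee
\]
is injective on $\HH$. The motive $N'$ has cells in degrees $j\leq0$, and its top cell is $U(X)$. Define
\[
a:U(X)\to N\to U(\sT),\qquad b:U(\sT)\to N'\to U(X).
\]

The composite $N\to N'$ has rank $d$ on $\HH$, hence on $V$ by Lemma~\ref{lemweights}. Descend it to a finitely generated field. A cell of degree $j$ contributes to $V_i$ in weight $j-i$. So $V_i(N)$ has weights $\geq-i$ and $V_i(N')$ has weights $\leq-i$, and the image of the first in the second is pure of weight $-i$. The cokernel of $V_i(X)\to V_i(N)$ has weights $>-i$, and the kernel of $V_i(N')\to V_i(X)$ has weights $<-i$. Therefore
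\begin{equation}\label{eqba}
ba\text{ has rank }d\text{ on }V(X),\text{ on }\HP(X)\text{ and on }\HH(X).
\end{equation}
Since $\dim\HH(\sT)=d$, the map $a$ is surjective and $b$ is injective on $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The topological realization of a presheaf depends only on its restriction to smooth schemes \cite[Theorem 3.18]{Bla}. So Proposition~\ref{propnoeth} gives $\Ktop(M)\simeq\Ktop(\sT)$, and
\[
\Ktop_*(\sT)\otimes\bC=\colim_\alpha\Ktop_*(N_\alpha)\otimes\bC=\colim_\alpha\HP_*(N_\alpha).
\]
By \eqref{eqcolim}, each $N_\alpha$ has a transition map to a later term with rank at most $d$ on $\HH$. By Lemma~\ref{lemweights} this map has rank at most $d$ on $\HP$. Hence $(\Ktop_0\oplus\Ktop_1)(\sT)\otimes\bC$ has dimension at most $d$.

On the other hand, $\dim\HP(\sT)\leq d$. By \eqref{eqba}, equality holds, and $a$ is surjective and $b$ injective on $\HP$. The Chern character of $X$ is an isomorphism, so that of $\sT$ is surjective. By the dimension bound it is bijective.

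It follows that $b$ embeds $\Ktop_i(\sT)/\mathrm{torsion}$ into the finitely generated group $\Ktop_i(X)/\mathrm{torsion}$. The map $a$ is surjective on the graded pieces of the Hodge filtrations, so the filtration on $\HP_i(\sT)$ is the image of that on $\HP_i(X)$. Thus $\Ktop_i(\sT)_\Q$, with its Hodge filtration, is the quotient of $\Ktop_i(X)_\Q$ by the Hodge substructure $\ker(ba)$. It is therefore polarizable and pure of weight $-i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We apply the above to $\sT_C$, with $F=C$. Put
\[
V_i^{\TC}(\sT)=\pi_i\LK\TC(\sT_{\sO_C};\Z_p)[1/p].
\]
Matsumoto proves that this is a crystalline representation of dimension $\dim_K\HP_i(\sT_K/K)$, and that
\begin{equation}\label{eqMats}
\pi_i\TP(\sT_k;\Z_p)\otimes_W\Bcry\simeq V_i^{\TC}(\sT)\otimes_{\Q_p}\Bcry
\end{equation}
compatibly with $G_K$ and Frobenius. For large $i$ this is \cite[Theorem 1.11(1)]{M1} combined with \cite[Theorems 1.2 and 1.4, Proposition 2.14]{M2}. It follows for all $i$, because replacing $i$ by $i+2$ is a Tate twist on both sides. In particular $V_0^{\TC}\oplus V_1^{\TC}$ has dimension at most $d$, both for $\sT$ and for $\sT^{\op}$.

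By \cite[Theorem 2.16]{BCM} we have $\LK\K(\sT_{\sO_C})\simeq\LK\K(\sT_C)$. The cyclotomic trace therefore gives $G_K$-equivariant maps
\[
\mathrm{tr}:V_i(\sT_C)\to V_i^{\TC}(\sT),
\]
and likewise for $\sT^{\op}$. The trace is multiplicative, and it is injective on $V_0(C)=\Q_p$. So the Euler pairing on $V$ is the pullback of the Euler pairing on $V^{\TC}$.

Let $b^\vee:U(X)\to U(\sT_C^{\op})$ be the dual of $b$. Then
\[
\langle ax,b^\vee y\rangle=\langle bax,y\rangle\qquad(x\in V_i(X),\ y\in V_{-i}(X)).
\]
The pairing on $V(X)$ is perfect by Poincar\'e duality. By \eqref{eqba}, the ranks of the displayed pairing for $i=0$ and $i=1$ thus add up to $d$. Comparing with the dimension of $V^{\TC}$, we see that $\mathrm{tr}\circ a$ and $\mathrm{tr}\circ b^\vee$ are surjective and that the pairing on $V^{\TC}$ is perfect. Hence the kernel of $\mathrm{tr}$ is the radical of the Euler pairing, and
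\[
V_i^{\mathrm{num}}(\sT_C)\simeq V_i^{\TC}(\sT).
\]
Together with \eqref{eqMats}, this proves (1).

For (2), spread out $X$, $a$ and $b$ over a finitely generated $K$-subalgebra of $C$. The rank of $ba$ on Hochschild homology is constant on a dense open subset of its spectrum. Specializing at a closed point of that subset, we may assume that $X$, $a$ and $b$ are defined over a finite extension $K'$ of $K$. Property \eqref{eqba} persists by Lemma~\ref{lemweights}. Then $\mathrm{tr}\circ a$ is a $G_{K'}$-equivariant surjection from $V_i(X_C)=\bigoplus_nH_{\text{\'et}}^{2n-i}(X_C,\Q_p(n))$.

For (3), we have $\LK\K(\sT_\bC)\simeq\Ktop(\sT_\bC)^\wedge_p$ by \cite{AH}. The resulting maps $\Ktop_i(\sT_\bC)\otimes\Q_p\to V_i^{\mathrm{num}}(\sT_C)$ are surjective, since their images contain the image of $a$. By Theorem~\ref{thmB} both sides have total dimension $d$, so these maps are bijective. Finally, each $\Ktop_i(\sT_\bC)$ is the direct sum of a finitely generated free group and a torsion group. If the $p$-primary torsion has bounded exponent, it follows that $V_i(\sT_C)=\Ktop_i(\sT_\bC)\otimes\Q_p$. In that case the radical vanishes, and (1) is Conjecture~\ref{conjM} for $\sT$.
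\end{proof}

\end{document}
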